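\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Zh}{\widehat{\mathbf{Z}}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Qt}{\widetilde{\mathcal{Q}}}
\newcommand{\E}{\mathop{\mathbf{E}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}

\begin{document}

\title[Higher correlations of square-tiled surfaces]{Higher correlations of square-tiled surfaces and a Hardy--Littlewood theorem for simple closed curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an asymptotic formula for the number of square-tiled surfaces in a connected component of a stratum whose foliations in any finite set of rational directions have prescribed topological types. We deduce the analogue for mapping class group orbits of the Hardy--Littlewood prime $k$-tuples conjecture: in train track coordinates, the types of finitely many fixed translates of a random multi-curve are asymptotically independent, up to congruence conditions. These results extend theorems of Mirzakhani for one translate and of Delecroix, Goujard, Zograf, and Zorich for two directions.
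\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Mirzakhani \cite{Mir08} showed that the simple closed multi-curves of a given topological type have a uniform positive density among the integer points of the space of measured foliations. Delecroix, Goujard, Zograf, and Zorich \cite{DGZZ20} showed that the vertical and horizontal cylinder decompositions of a random square-tiled surface are asymptotically independent, and Arana-Herrera \cite{Ara20} related the two results. Power saving error terms were obtained by Eskin, Mirzakhani, and Mohammadi \cite{EMM22} for curves and by Arana-Herrera \cite{Ara22} for square-tiled surfaces.

These theorems describe a mapping class group orbit at large scales, as the prime number theorem describes the primes. This is enough to treat two directions, because the real and imaginary parts $x,y$ of the periods are independent variables. It is not enough for three, where one has to control the types of $x$, $y$, and $x+y$ at once. Nor does it tell us how often $x$ and a fixed translate $x+r$ are both connected, which is the counterpart of the twin prime problem. On the torus the type of a multi-curve is a greatest common divisor and such questions are elementary; see \cite{Mar22}. In higher genus, as far as we know, both were open.

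In this paper we solve both problems, for any number of directions and any number of translates. In each case all correlations between topological types are accounted for by congruences.

\subsection*{Main results.} Let $\Q$ be a connected component of a stratum of quadratic differentials, possibly squares of Abelian differentials, of complex dimension $h$. A primitive vector $\xi=(a,b)\in\Z^2$ determines on every square-tiled surface the measured foliation $|a\,\mathrm{d}\Re z+b\,\mathrm{d}\Im z|$. Its core curves, weighted by the transverse measures of their cylinders, form an integral multi-curve. We call it the core multi-curve in direction $\xi$. The vectors $(1,0)$ and $(0,1)$ give the vertical and horizontal core multi-curves.

Denote by $sq(\Q,L)$ the number of square-tiled surfaces in $\Q$ with at most $L$ squares. Given directions $\boldsymbol{\xi}=(\xi_1,\dots,\xi_k)$ and integral multi-curves $\boldsymbol{\gamma}=(\gamma_1,\dots,\gamma_k)$, denote by $sq(\boldsymbol{\gamma},\boldsymbol{\xi},\Q,L)$ the number of those whose core multi-curve in direction $\xi_i$ has the topological type of $\gamma_i$ for every $i$.

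Let $\Zh$ be the profinite completion of $\Z$, with its Haar probability measure. In \S2 we attach to every type $\gamma$ a \emph{local density} $\rho_\gamma\colon\Zh^h\to[0,1]$. Its average over a residue class is the asymptotic proportion of integer points of that class which have type $\gamma$.

\begin{theorem}
\label{theo:main}
Let $\Q$ be a connected component of a stratum of quadratic differentials and let $\xi_i=(a_i,b_i)$, $1\le i\le k$, be pairwise non-parallel primitive vectors. Then, for all integral multi-curves $\gamma_1,\dots,\gamma_k$,
\[
\lim_{L\to\infty}\frac{sq(\boldsymbol{\gamma},\boldsymbol{\xi},\Q,L)}{sq(\Q,L)}=\int_{\Zh^h}\int_{\Zh^h}\prod_{i=1}^k\rho_{\gamma_i}(a_iz+b_iz')\,dz\,dz'.
\]
\end{theorem}

Now let $S$ be a closed, oriented surface of genus $g\geq2$ and $\tau$ a maximal, generic, birecurrent train track on $S$. Identify the integer solutions of its switch conditions with $\Z^h$, where $h=6g-6$. The non-negative solutions are the integral multi-curves carried by $\tau$. In the next statement the local densities are those of the principal stratum.

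\begin{theorem}
\label{theo:HL}
Let $r_1,\dots,r_k\in\Z^h$ be distinct and let $\gamma_1,\dots,\gamma_k$ be integral multi-curves on $S$. Then, for every bounded, open, convex set $U$ of positive weights on $\tau$,
\begin{multline*}
\lim_{L\to\infty}\frac{\#\{x\in LU\cap\Z^h \ |\ x+r_i\in\mathrm{Mod}(S)\cdot\gamma_i\text{ for every }i\}}{L^h}\\
=\vol(U)\int_{\Zh^h}\prod_{i=1}^k\rho_{\gamma_i}(z+r_i)\,dz.
\end{multline*}
\end{theorem}

\begin{remark}
For simple closed curves $\gamma_i$, the last integral is the product of the densities of the $k$ orbits, a $2$-adic factor, and the singular series
\[
\prod_{p\text{ odd}}\frac{1-n_p\,p^{-h}}{(1-p^{-h})^k},\qquad n_p:=\#\{r_1,\dots,r_k \bmod p\}.
\]
The congruence factor in Theorem \ref{theo:main} is already non-trivial for three directions. Both computations are at the end of \S4. A version of Theorem \ref{theo:HL} holds in every stratum; see Theorem \ref{theo:translates}.
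\end{remark}

\begin{remark}
Our proofs give no rate of convergence. For the vertical and horizontal directions we recover the leading term of the main theorem of \cite{Ara22}, but not its error term.
\end{remark}

\subsection*{Main ideas of the proof.} Following the scheme of Green and Tao \cite{GT10} for linear equations in primes, we reduce Theorem \ref{theo:main} to a statement about correlations with nilsequences. We lift an arbitrary nilsequence on $\Z^h$ to one which is equivariant under $\mathrm{GL}_h(\Z)$; see Proposition \ref{prop:model}. Correlations then define an invariant function on a flat bundle of nilmanifolds over $\Q$. To this function we apply Mirzakhani's argument by invariance and absolute continuity, together with Moore's theorem as in \cite{DGZZ20}. Frantzikinakis and Host \cite{FH17} proved a uniformity theorem in a similar spirit for multiplicative functions.

Gowers norms do not control correlations with fixed translates, so Theorem \ref{theo:HL} needs two further steps. First, if $x_0$ is a simple closed curve, the multi-curves $x+jx_0$ are core multi-curves of a single square-tiled surface in different directions. Theorem \ref{theo:main} thus gives independence along lines. Second, the Dehn twist about $x_0$ preserves types and slides the translates $r_i$ along such lines at different speeds. This gives independence on average near $x_0$, and mixing of the Teichm\"uller flow spreads it everywhere. Trading a fixed translate for an average by means of a symmetry is also the basis of Tao's work on the Chowla conjecture \cite{Tao17}, where the symmetry is dilation.

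\subsection*{Outline of the paper.} In \S2 we study integer points in period coordinates and define the local densities. In \S3 we prove that mapping class group orbits are Gowers uniform relative to these densities. In \S4 we prove Theorems \ref{theo:main} and \ref{theo:HL}.

\section{Integer points in period coordinates}

\subsection*{Outline of this section.} We first fix notation and refine topological types to diagrams. We then prove an equidistribution principle for flat bundles, Proposition \ref{prop:bundle}, and use it to construct the local densities.

\subsection*{Period coordinates.} Given $q\in\Q$, let $(\widehat S,\omega)$ be its holonomy double cover and $\widehat\Sigma$ the preimage of its singularities. The anti-invariant classes in $H^1(\widehat S,\widehat\Sigma;\R)$ which are integral on all saddle connections form a lattice of rank $h$. Let $\Qt$ be a connected component of the space of such covers equipped with a basis of this lattice. The classes of $\Re\omega$ and $\Im\omega$ give a local homeomorphism
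\[
(x,y)\colon\Qt\to\R^h\times\R^h.
\]
The stabilizer $\Gamma\subseteq\mathrm{GL}_h(\Z)$ of $\Qt$ is the monodromy group. It acts properly discontinuously, by $(x,y)\mapsto(Mx,My)$ in coordinates, and $\Q=\Qt/\Gamma$. The group $\mathrm{GL}_2^+(\R)$ acts on $\Qt$ by taking linear combinations of $x$ and $y$, and this action commutes with $\Gamma$.

Square-tiled surfaces are the points with integer coordinates. The area equals $\langle x,y\rangle$ for a $\Gamma$-invariant alternating form $\langle\cdot,\cdot\rangle$ on $\R^h$. Lebesgue measure induces a finite $\mathrm{SL}_2(\R)$-invariant measure on the unit area locus $\Q_1$, and the flow
\[
g_t(x,y):=(e^{-t}x,e^ty)
\]
is mixing for this measure \cite{Mas82,Vee86}.

\begin{proposition}
\label{prop:poly}
Every non-zero real homogeneous polynomial of degree $d\geq1$ on $\R^h$ has an infinite $\Gamma$-orbit.
\end{proposition}

\begin{proof}
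If the orbit were $\{P_1,\dots,P_n\}$, then $\sum_i P_i(x)^2$ would descend to an almost everywhere positive function on $\Q_1$. The flow $g_t$ multiplies this function by $e^{-2dt}$, which is impossible for a flow preserving a finite measure.
\end{proof}

\subsection*{Diagrams.} If the coordinate $x$ of a differential is integral, its vertical foliation consists of cylinders of integer widths. The \emph{diagram} of the differential is the class of this measured foliation up to orientation preserving homeomorphisms which respect the singularities. Whitehead moves are not allowed, so a diagram is a combinatorial cylinder diagram together with the widths of its cylinders. Each topological type corresponds to finitely many diagrams.

The differentials with a given diagram $D$ are parametrized by a convex set: one chooses the lengths of the vertical saddle connections and the twists. Hence the coordinates $x$ of their lifts to $\Qt$ form a single orbit $\Gamma x_D\subseteq\Z^h$. Moreover, counting integer values of these parameters shows that the proportion of square-tiled surfaces with at most $L$ squares which have diagram $D$ converges to a number $P(D)>0$; see \cite[\S4]{DGZZ20} and \cite[\S2]{Ara22}.

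For a square-tiled surface $q$ and a primitive vector $\xi$, let $D(q;\xi)$ be the diagram of $Aq$, where $A\in\mathrm{SL}_2(\Z)$ is any matrix with first row $\xi$. It determines the type of the core multi-curve in direction $\xi$.

A \emph{box} is an open set $W\subseteq\Qt$ which period coordinates identify with a product $U\times U'$ of bounded convex sets, and on which some triangulation by saddle connections persists. Every point lies in a box. Given $x\in\Z^h\cap LU$ with $L>0$, choose $y\in U'$ and stretch the point $(x/L,y)$ of $W$ horizontally by $L$. Denote the diagram of the result by $D_W(x)$.

This does not depend on $L$ or $y$. Indeed, any two such surfaces are assembled from triangles whose edges have the same horizontal components, so the map which is affine on triangles identifies their vertical measured foliations. It follows that $D_W$ and $D_{W'}$ agree on the rays through any box contained in $W\cap W'$, and that
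\begin{equation}
\label{eq:equiv}
D_{MW}(Mx)=D_W(x)\quad\text{for }M\in\Gamma,\qquad D_{g_tW}(x)=D_W(x)\quad\text{for }t\in\R.
\end{equation}

\subsection*{From boxes to strata.} Fix a non-principal ultrafilter on $\mathbf{N}$. Limits in a variable $n$ are always taken along it. A bounded function of $L$ converges to $A$ as $L\to\infty$ if and only if it does so in this sense along every sequence $L_n\to\infty$.

\begin{proposition}
\label{prop:global}
Let $F$ be a bounded function on the square-tiled surfaces of $\Q$ and let $L_n\to\infty$. Suppose every point of $\Qt$ has a coordinate neighborhood such that, for all smooth $w$ compactly supported in it,
\[
\lim_n L_n^{-2h}\sum_{x,y\in\Z^h}w(x/L_n,y/L_n)\,F(x,y)=A\int w.
\]
Then the average of $F$ over the surfaces with at most $L_n^2$ squares converges to $A$.
\end{proposition}

\begin{proof}
The ratio $sq(\Q,L^2)/L^{2h}$ converges to the volume of the set of differentials in $\Q$ of area at most one; see \cite{EO01} and \cite[\S4]{DGZZ20}. Thus a cutoff function with compact support, which captures almost all of this volume, asymptotically captures almost all of the rescaled square-tiled surfaces. Now use a partition of unity.
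\end{proof}

\subsection*{Flat bundles.} Let $Y$ be a compact metric space on which $\Gamma$ acts by homeomorphisms preserving a probability measure $\nu$. Let $L_n\to\infty$. We say that maps $\Theta_n\colon\Z^h\to Y$ \emph{equidistribute} if
\[
\lim_n L_n^{-h}\sum_{x\in\Z^h}\delta_{(x/L_n,\Theta_n(x))}=\mathrm{Leb}\times\nu
\]
against continuous functions of compact support on $\R^h\times Y$.

\begin{proposition}
\label{prop:bundle}
Suppose the maps $\Theta_n$ are $\Gamma$-equivariant and equidistribute. For every diagram $D$ there is a $\Gamma$-invariant measurable function $\varphi\colon Y\to[0,1]$ such that, for every box $W=U\times U'$,
\[
\lim_n L_n^{-h}\sum_{\substack{x\in L_nU\cap\Z^h\\ D_W(x)=D}}\delta_{(x/L_n,\Theta_n(x))}=\mathrm{Leb}|_U\times\varphi\nu.
\]
\end{proposition}

\begin{proof}
The limit is dominated by $\mathrm{Leb}\times\nu$, so it has a density $\varphi_W\colon U\times Y\to[0,1]$. Regard $\varphi_W$ as a function on $W\times Y$ which does not depend on $y$. These functions agree almost everywhere on overlaps. By \eqref{eq:equiv} and the equivariance of $\Theta_n$, they define a $\Gamma$-invariant function $\varphi$ on $\Qt\times Y$.

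Let $\mathrm{SL}_2(\R)$ act on $(\Qt\times Y)/\Gamma$ through the first factor. The part where the area is at most a given constant is invariant and has finite measure. The function $\varphi$ is fixed by the shears $(x,y)\mapsto(x,y+sx)$. In a unitary representation of $\mathrm{SL}_2(\R)$, a vector fixed by a unipotent one-parameter subgroup is fixed by the whole group \cite{Moo66}. Hence $\varphi$ is fixed by the rotation $(x,y)\mapsto(y,-x)$, and so it is locally independent of $x$ as well. As $\Qt$ is connected, $\varphi$ is a function on $Y$.
\end{proof}

\subsection*{Local densities.} Let $\mathcal{O}_D$ be the closure of $\Gamma x_D$ in $\Zh^h$ and $|\mathcal{O}_D|$ its Haar measure.

\begin{proposition}
\label{prop:density}
We have $|\mathcal{O}_D|>0$. For $Y=\Zh^h$ and $\Theta_n(x)=x$, and for any sequence $L_n\to\infty$, the function in Proposition \ref{prop:bundle} is
\[
\rho_D:=\frac{P(D)}{|\mathcal{O}_D|}\,\one_{\mathcal{O}_D}.
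\]
\end{proposition}

\begin{proof}
The function $\varphi$ vanishes outside $\mathcal{O}_D$. It is invariant under the closure of $\Gamma$ in $\mathrm{GL}_h(\Zh)$, a compact group which is transitive on $\mathcal{O}_D$. So $\varphi$ is a multiple of $\one_{\mathcal{O}_D}$. Proposition \ref{prop:global}, applied to the indicator function of having diagram $D$, gives $\int\varphi=P(D)>0$.
\end{proof}

We define $\rho_\gamma$ to be the sum of $\rho_D$ over the diagrams of type $\gamma$. Denote by $\rho_D^m$ the function obtained by averaging $\rho_D$ over residue classes modulo $m!$. It is $\Gamma$-invariant and takes values in $[0,1]$. By martingale convergence,
\[
\varepsilon_m(D):=\|\rho_D-\rho_D^m\|_{L^1}\to0\qquad\text{as }m\to\infty.
\]

\section{Gowers uniformity of mapping class group orbits}

\subsection*{Outline of this section.} We recall three results about nilmanifolds. We then construct equivariant models of nilsequences and combine them with Proposition \ref{prop:bundle} to prove Theorem \ref{theo:gowers}.

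\subsection*{Nilmanifolds.} A nilmanifold is a quotient $G/\Lambda$ of a connected, simply connected nilpotent Lie group by a lattice. The $\mathbf{Q}$-span of $\log\Lambda$ is a rational structure on the Lie algebra $\mathfrak{g}$. A horizontal character is a homomorphism of Lie algebras $\eta\colon\mathfrak{g}\to\R$ with $\eta(\log\Lambda)\subseteq\Z$. We write $\E$ for an average over a finite set and $[K]:=\{1,\dots,K\}$. For a finitely supported function $f\colon\Z^h\to\R$ and $s\geq2$, the Gowers norm at scale $L$ is given by
\[
\|f\|_{s,L}^{2^s}:=L^{-(s+1)h}\sum_{x,t_1,\dots,t_s\in\Z^h}\ \prod_{e\in\{0,1\}^s}f(x+e_1t_1+\dots+e_st_s).
\]

\begin{theorem}\cite[Theorem 1.3]{GTZ12}
\label{theo:inverse}
Given $h,s,C,\delta$ there are $c>0$, a finite set of nilmanifolds, and a Lipschitz bound with the following property. Let $L\geq1$ and let $f\colon\Z^h\to[-1,1]$ be supported in $[-CL,CL]^h$, with $\|f\|_{s,L}\geq\delta$. Then there are $G/\Lambda$ in the finite set, a polynomial $P\colon\Z^h\to\mathfrak{g}$ of degree at most $s$, and a function $F$ on $G/\Lambda$ with $|F|\leq1$ obeying the Lipschitz bound, such that
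\[
\Big|L^{-h}\sum_x f(x)F(\exp(P(x))\Lambda)\Big|\geq c.
\]
\end{theorem}

The cited statement is the case $h=1$. For general $h$, apply it to the pushforward of $f$ under $x\mapsto\sum_j B^{j-1}x_j$, where $B=\lceil10CL\rceil$. On $[-CL,CL]^h$ this linear map preserves and reflects the relation $x+x'=x''+x'''$. It is therefore a bijection on parallelepipeds, and it changes the Gowers norm by a bounded factor.

\begin{theorem}\cite[Theorem 8.6 and erratum]{GT12}
\label{theo:equid}
Fix $h$, $d$, a nilmanifold $G/\Lambda$, a continuous function $F$ on it, and $\delta>0$. There are $C>0$ and a finite set of non-zero horizontal characters with the following property. If $P\colon\Z^h\to\mathfrak{g}$ is a polynomial of degree at most $d$ and
\[
\Big|\E_{x\in[K]^h}F(\exp(P(x))\Lambda)-\int F\Big|>\delta,
\]
then, for some $\eta$ in the set and all $j\geq1$, every coefficient of degree $j$ of $\eta\circ P$ is within $CK^{-j}$ of an integer.
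\end{theorem}

\begin{theorem}\cite{BG15}
\label{theo:BG}
A countable group of automorphisms of a nilmanifold $G/\Lambda$ acts ergodically if it acts ergodically on the torus $G/[G,G]\Lambda$, that is, if every non-zero horizontal character has an infinite orbit.
\end{theorem}

\subsection*{Equivariant models.} Factoring polynomial sequences and lifting them to free nilpotent groups are standard devices; see \cite{GT12,GTZ12}. The point of the next proposition is that the lift can be made equivariant and equidistributed at the same time.

\begin{proposition}
\label{prop:model}
Let $L_n\to\infty$. Let $G/\Lambda$ be a nilmanifold, $F$ a continuous function on it with $|F|\leq1$, and $P_n\colon\Z^h\to\mathfrak{g}$ polynomials of bounded degree. There are a nilmanifold $N/\Delta$ on which $\mathrm{GL}_h(\Z)$ acts by automorphisms, equivariant maps $\theta_n\colon\Z^h\to N/\Delta$, and a continuous function $\Psi$ on $\R^h\times\Zh^h\times N/\Delta$ with $|\Psi|\leq1$, such that:
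\begin{enumerate}
\item $F(\exp(P_n(x))\Lambda)-\Psi(x/L_n,x,\theta_n(x))\to0$, uniformly for $x/L_n$ bounded;
\item the maps $x\mapsto(x,\theta_n(x))$ equidistribute in $\Zh^h\times N/\Delta$;
\item every finite index subgroup of $\Gamma$ acts ergodically on $N/\Delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let ${}^*\R$ and ${}^*\Z$ be the rings of real and integer sequences modulo the ultrafilter. Regard $L=(L_n)$ as an element of ${}^*\R$ and $P=(P_n)$ as a polynomial whose coefficients, in a rational basis of $\mathfrak{g}$, lie in ${}^*\R$. For $d\geq0$ let $S_d\subseteq{}^*\R$ be the set of elements of size $O(L^{-d})$. Choose a $\mathbf{Q}$-linear complement
\[
{}^*\R=(S_d+\mathbf{Q}\cdot{}^*\Z)\oplus V_d.
\]
Notice that $V_0=0$. Call a polynomial \emph{slow}, \emph{rational}, or \emph{generic} if, for every $d$, its coefficients of degree $d$ lie in $S_d$, $\mathbf{Q}\cdot{}^*\Z$, or $V_d$, respectively. Each class is closed under addition.

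We claim that
\begin{equation}
\label{eq:factor}
\exp P=\exp(E)\exp(A)\exp(R)
\end{equation}
with $E$ slow, $A$ generic, and $R$ rational. Suppose this holds modulo the $j$-th term $G_j$ of the lower central series, as it does for $j=1$. By the Baker--Campbell--Hausdorff formula, the discrepancy is the exponential of a polynomial with values in the rational subspace $\mathfrak{g}_j$. Write that polynomial as $E'+A'+R'$, with the three terms slow, generic, and rational and with values in $\mathfrak{g}_j$. Since $G_j$ is central modulo $G_{j+1}$, the polynomials $E+E'$, $A+A'$, $R+R'$ satisfy \eqref{eq:factor} modulo $G_{j+1}$. The claim follows by induction.

There is a real polynomial $E_0$ such that $E_n(x)-E_0(x/L_n)\to0$ uniformly for $x/L_n$ bounded. The coefficients of $R$ have a fixed common denominator, so the elements $\exp R_n(x)$ lie in a fixed lattice containing $\Lambda$. The polynomial
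\[
\log\big(\exp(-R(x))\exp(R(x+x'))\big)
\]
also has coefficients with a fixed denominator, and it vanishes for $x'=0$. So it takes values in $\log\Lambda$ when $x'\in m\Z^h$, for a suitable fixed $m$. Consequently $\exp(R_n(x))\Lambda=\lambda_x\Lambda$, where $\lambda_x$ is a rational element of $G$ depending only on $x\bmod m$.

For each $d\geq1$ choose a $\mathbf{Q}$-basis $(\alpha_{d,a})_a$ of the span of the degree $d$ coefficients of $A$. Then
\[
A(x)=\sum_{d,a}\alpha_{d,a}\,A_{d,a}(x^d),
\]
where the sum is finite and $A_{d,a}\colon\mathrm{Sym}^d(\R^h)\to\mathfrak{g}$ are rational linear maps. Let $\mathfrak{n}$ be the free nilpotent Lie algebra, of the same step as $\mathfrak{g}$, on the vector space $\bigoplus_{d,a}\mathrm{Sym}^d(\R^h)$. Set $N:=\exp\mathfrak{n}$. The maps $A_{d,a}$ extend to a rational homomorphism $\pi\colon N\to G$.

The group $\mathrm{GL}_h(\Z)$ acts on $\mathfrak{n}$ by automorphisms and preserves its natural integral form $\mathfrak{n}_\Z$. For a sufficiently divisible integer $l$, the set $\Delta:=\exp(l\mathfrak{n}_\Z)$ is an invariant lattice in $N$ and $\pi(\Delta)\subseteq\lambda_x\Lambda\lambda_x^{-1}$ for all $x$. Define
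\[
\theta(x):=\exp\big((\alpha_{d,a}x^d)_{d,a}\big)\Delta,\qquad
\Psi(u,z,v\Delta):=F\big(\exp(E_0(u))\,\pi(v)\,\lambda_z\Lambda\big).
\]
Choosing sequences representing the $\alpha_{d,a}$ gives equivariant maps $\theta_n$. Property (1) follows from \eqref{eq:factor}.

A horizontal character $\eta$ of $N/\Delta$ is given by a tuple $(\eta_{d,a})$ of rational homogeneous polynomials on $\R^h$ of degrees $d\geq1$. Property (3) thus follows from Proposition \ref{prop:poly} and Theorem \ref{theo:BG}.

For (2) it suffices to show that $\theta_n$ equidistributes on all sets $b_n+m'[K_n]^h$, where $m'\geq1$ is fixed and $K_n/L_n$ is bounded below. Otherwise Theorem \ref{theo:equid} provides a non-zero horizontal character $\eta$, which we may take independent of $n$. Let $d$ be the largest degree for which some $\eta_{d,a}$ is non-zero. The degree $d$ part of the relevant polynomial is $(m')^d\sum_a\alpha_{d,a}\eta_{d,a}$, and its coefficients must lie in $S_d+{}^*\Z$. By the linear independence of the $\alpha_{d,a}$, one of these coefficients is a non-zero element of $V_d$. This is a contradiction.
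\end{proof}

\subsection*{Uniformity.} We can now prove the main result of this section.

\begin{theorem}
\label{theo:gowers}
For every box $W=U\times U'$, every diagram $D$, and every $s\geq2$,
\[
\lim_{m\to\infty}\limsup_{L\to\infty}\big\|\one_{LU}\cdot(\one_{\{D_W=D\}}-\rho_D^m)\big\|_{s,L}=0.
\]
\end{theorem}

\begin{proof}
Fix $\delta>0$ and $m$, and suppose the norm is at least $\delta$ along a sequence $L_n\to\infty$. Theorem \ref{theo:inverse} gives correlations of size at least $c$, where $c>0$ does not depend on $m$. Along the ultrafilter the nilmanifold is constant and the Lipschitz functions converge uniformly. Proposition \ref{prop:model} then gives
\begin{equation}
\label{eq:corr}
\Big|\lim_n L_n^{-h}\sum_{x\in L_nU\cap\Z^h}\big(\one_{\{D_W(x)=D\}}-\rho_D^m(x)\big)\Psi(x/L_n,x,\theta_n(x))\Big|\geq c.
\end{equation}

Apply Proposition \ref{prop:bundle} with $Y=\Zh^h\times N/\Delta$, and expand the resulting invariant function $\varphi$ in characters of $\Zh^h$. Each character is fixed by a finite index subgroup of $\Gamma$. Its coefficient is a function on $N/\Delta$ invariant under that subgroup, hence constant. So $\varphi$ is a function on $\Zh^h$, and $\varphi=\rho_D$ by Proposition \ref{prop:density}.

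The limit in \eqref{eq:corr} is therefore the integral of $(\rho_D-\rho_D^m)\Psi$ over $U\times Y$. We conclude that $c\leq\vol(U)\,\varepsilon_m(D)$, which fails for all large $m$.
\end{proof}

\section{Counting square-tiled surfaces and multi-curves}

\subsection*{Outline of this section.} We first prove Theorem \ref{theo:main}. We then use it to show independence along lines, on average over Dehn twists, and finally for fixed translates. This yields Theorem \ref{theo:HL}.

\subsection*{Several directions.} We need a slightly stronger form of Theorem \ref{theo:main}. A $\Gamma$-invariant function $\phi$ on $\Zh^h$ gives a well defined function $\phi(ax+by)$ on square-tiled surfaces.

\begin{proposition}
\label{prop:directions}
For $1\le i\le k$, let $\xi_i=(a_i,b_i)$ be pairwise non-parallel primitive vectors, $D_i$ diagrams, and $\phi_i\colon\Zh^h\to[0,1]$ locally constant $\Gamma$-invariant functions. As $L\to\infty$, the average of
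\[
\prod_{i=1}^k\big(\one_{\{D(q;\xi_i)=D_i\}}-\phi_i(a_ix+b_iy)\big)
\]
over the square-tiled surfaces $q\in\Q$ with at most $L$ squares converges to
\[
\int_{\Zh^h}\int_{\Zh^h}\prod_{i=1}^k(\rho_{D_i}-\phi_i)(a_iz+b_iz')\,dz\,dz'.
\]
\end{proposition}

\begin{proof}
We verify the hypothesis of Proposition \ref{prop:global}. For $k=1$ it follows from Proposition \ref{prop:density}, so let $k\geq2$. Fix $q_0\in\Qt$ and matrices $A_i\in\mathrm{SL}_2(\Z)$ with first rows $\xi_i$. Choose boxes $W_i=U_i\times U_i'$ around the points $A_iq_0$. If $w$ is supported close enough to $q_0$, the sum to be evaluated is
\begin{equation}
\label{eq:multi}
L^{-2h}\sum_{x,y\in\Z^h}w(x/L,y/L)\prod_{i=1}^kf_i(a_ix+b_iy),
\end{equation}
where $f_i:=\one_{LU_i}\cdot(\one_{\{D_{W_i}=D_i\}}-\phi_i)$.

For arbitrary functions $f_i$ bounded by one and supported in $LU_i$, the expression \eqref{eq:multi} is $O(\min_i\|f_i\|_{k,L})$. This is the generalized von Neumann inequality; compare \cite{GT10}. To see it, work modulo a prime comparable to a large multiple of $L$ and expand $w$ in an absolutely convergent Fourier series. Each character of $(x,y)$ can be absorbed into $f_1$ and $f_2$ without changing their Gowers norms. For $j\neq i$, the translations $(x,y)\mapsto(x+b_jt,y-a_jt)$ fix the argument of $f_j$ and move that of $f_i$ by an invertible multiple of $t$. One application of the Cauchy--Schwarz inequality for each $j\neq i$ removes $f_j$ and gives the bound.

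By Theorem \ref{theo:gowers} we may therefore replace each $\one_{\{D_{W_i}=D_i\}}$ by $\rho_{D_i}^m$, with an error whose upper limit in $L$ tends to zero as $m\to\infty$. After this replacement the product is periodic on the support of $w$, so \eqref{eq:multi} converges to
\[
\int w\cdot\iint\prod_{i=1}^k(\rho^m_{D_i}-\phi_i)(a_iz+b_iz')\,dz\,dz'.
\]
Each map $(z,z')\mapsto a_iz+b_iz'$ preserves Haar measure, so we can let $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
Take $\phi_i=0$ in Proposition \ref{prop:directions} and sum over the diagrams $D_i$ of type $\gamma_i$.
\end{proof}

\subsection*{Lines.} Every component $\Q$ contains a differential with a single vertical cylinder \cite{Zor08}; marked points, if present, can be placed on its boundary. Normalize the width to be one. Let $D_0$ be the resulting diagram and $x_0\in\Z^h$ the first coordinate of a lift to $\Qt$. Varying the lengths of the vertical saddle connections and the twist gives a family
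\[
q(x_0,y)\in\Qt,\qquad y\in\mathcal{C},
\]
where $\mathcal{C}\subseteq\R^h$ is an open convex cone invariant under translation by $\R x_0$.

The circumference of the cylinder of $q(x_0,y)$ is its area $\langle x_0,y\rangle$. So the Dehn twist about its core curve acts by the element $T\in\Gamma$ given by
\begin{equation}
\label{eq:twist}
T^jy=y+j\langle x_0,y\rangle x_0,\qquad j\in\Z.
\end{equation}
For $X\in\mathcal{C}\cap\Z^h$, let $H(X):=D(q(x_0,X);(0,1))$ be the horizontal diagram of the square-tiled surface $q(x_0,X)$. Since $q(x_0,X+jx_0)$ is a vertical shear of $q(x_0,X)$,
\begin{equation}
\label{eq:H}
H(TX)=H(X),\qquad H(X+jx_0)=D(q(x_0,X);(j,1)).
\end{equation}

\begin{proposition}
\label{prop:lines}
Let $B$ be a ball with closure in $\mathcal{C}$, let $D$ be a diagram, and let $f:=\one_{\{H=D\}}-\rho_D^m$. For all $l\geq1$ and all distinct integers $j_1,\dots,j_l$,
\[
\limsup_{L\to\infty}\Big|L^{-h}\sum_{X\in LB\cap\Z^h}\ \prod_{i=1}^lf(X+j_ix_0)\Big|\leq C_B\,\varepsilon_m(D)^{1/2},
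\]
where $C_B$ depends only on $B$.
\end{proposition}

\begin{proof}
Denote the product by $\psi(X)$ and fix $K\geq1$. Replacing $\psi(X)$ by its average $\E_{t\in[K]}\psi(X+tx_0)$ changes the normalized sum by $o(1)$. By \eqref{eq:H}, this average is the value at $q(x_0,X)$ of the function
\[
G(q):=\E_{t\in[K]}\prod_{i=1}^l\big(\one_{\{D(q;(j_i+t,1))=D\}}-\rho_D^m((j_i+t)x+y)\big).
\]
The surfaces $q(x_0,X)$ with $X\in LB$ have at most $C'L$ squares, for some $C'=C'(B)$. By proper discontinuity, each point of $\Q$ arises from $O_B(1)$ values of $X$. Since $sq(\Q,C'L)=O_B(L^h)$, the Cauchy--Schwarz inequality bounds the square of the normalized sum of $G(q(x_0,X))$ by $O_B(1)$ times the average of $G^2$ over all surfaces with at most $C'L$ squares.

Expand $G^2$ as an average over $t,t'\in[K]$. Outside a proportion $l^2/K$ of the pairs, the $2l$ directions involved are pairwise non-parallel. For such pairs, Proposition \ref{prop:directions} gives a limit of absolute value at most $\varepsilon_m(D)$. Now let $K\to\infty$.
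\end{proof}

\subsection*{Dehn twists.} Fix diagrams $D_1,\dots,D_k$ with $k\geq2$. For $r=(r_1,\dots,r_k)\in(\Z^h)^k$ set
\[
\mathfrak{S}(r):=\int_{\Zh^h}\prod_{i=1}^k\rho_{D_i}(z+r_i)\,dz.
\]
Then $\mathfrak{S}(Mr)=\mathfrak{S}(r)$ for $M\in\Gamma$. We say $r$ is \emph{separated} if the integers $\langle x_0,r_i\rangle$ are distinct. It is essential that the next bound is uniform in $r$.

\begin{proposition}
\label{prop:twists}
Let $B$ be a ball with closure in $\mathcal{C}$. There is $C=C(B,k)$ such that, for every separated $r$ and every interval $I$ of $J$ consecutive integers,
\[
\limsup_{L\to\infty}\bigg|\E_{j\in I}\frac{\#\{X\in LT^jB\cap\Z^h\ |\ H(X+r_i)=D_i\ \forall i\}}{\vol(B)L^h}-\mathfrak{S}(r)\bigg|\leq CJ^{-1/2^k}.
\]
\end{proposition}

\begin{proof}
Fix $m$ and replace the functions $\one_{\{H=D_i\}}$ by $\rho_{D_i}^m$, one at a time. Once all have been replaced, the expression converges as $L\to\infty$ to a number which tends to $\mathfrak{S}(r)$ as $m\to\infty$. After renumbering, each of the $k$ errors is a constant multiple of
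\[
\mathcal{E}:=\E_{j\in I}L^{-h}\sum_{X\in LB\cap\Z^h}\ \prod_{i=1}^kF_i(T^jX+r_i),
\]
where the $F_i$ are $T$-invariant, $|F_i|\leq1$, and $F_1=\one_{\{H=D_1\}}-\rho_{D_1}^m$.

Let $n_i:=\langle x_0,r_i\rangle$ and $G_i(X):=\one_{LB}(X)F_i(X+r_i)$. By \eqref{eq:twist},
\[
F_i(T^jX+r_i)=F_i(X+r_i-jn_ix_0).
\]
Translating $LB$ by a fixed vector affects $o(L^h)$ lattice points. Hence
\[
\mathcal{E}=\E_{j\in I}L^{-h}\sum_{X\in\Z^h}\prod_{i=1}^kG_i(X-jn_ix_0)+o(1).
\]

Let $K:=\lfloor\sqrt J\rfloor$. Replace $j$ by $j+t_2+\dots+t_k$ and average over $t_2,\dots,t_k\in[K]$. This costs $O(K/J)$. Then replace $X$ by $X+\sum_ln_lt_lx_0$. The argument of $G_i$ becomes
\[
X-jn_ix_0+\sum_{l=2}^k(n_l-n_i)t_l\,x_0,
\]
which for $i\geq2$ does not depend on $t_i$. Apply the Cauchy--Schwarz inequality once for each of $t_2,\dots,t_k$ to remove $G_2,\dots,G_k$. As $X$ ranges over $O_B(L^h)$ points for large $L$, we get
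\[
|\mathcal{E}|\leq O(K/J)+O\big(\mathcal{N}^{1/2^{k-1}}\big)+o(1),
\]
where
\[
\mathcal{N}:=\E_{t^0,t^1\in[K]^{k-1}}L^{-h}\sum_{X\in\Z^h}\ \prod_{e\in\{0,1\}^{k-1}}G_1\Big(X+\sum_{l=2}^k(n_l-n_1)t_l^{e_l}x_0\Big).
\]

Since $n_l\neq n_1$ for $l\geq 2$, the $2^{k-1}$ multiples of $x_0$ in this product are distinct outside a proportion $O_k(1/K)$ of the pairs $(t^0,t^1)$. Translating by $r_1$ and applying Proposition \ref{prop:lines} gives
\[
\limsup_{L\to\infty}\mathcal{N}=O\big(1/K+\varepsilon_m(D_1)^{1/2}\big).
\]
All implied constants depend only on $B$ and $k$. Letting $m\to\infty$ finishes the proof.
\end{proof}

\subsection*{Fixed translates.} We will use the norm of Avila, Gou\"ezel, and Yoccoz \cite[\S2.2]{AGY06}. On a tangent vector $v$ at $(\widehat S,\omega)$ it is $\sup_e|v(e)|/|\omega(e)|$, where $e$ runs over saddle connections. It defines a continuous, $\Gamma$-invariant Finsler metric on $\Qt$. If $v$ is tangent to the $x$ direction and $t\geq0$, then $g_t$ multiplies $|v(e)|$ by $e^{-t}$ and $|\omega(e)|$ by at least $e^{-t}$. So $g_t$ does not lengthen paths on which $y$ is constant.

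\begin{theorem}
\label{theo:translates}
Let $W=U\times U'$ be a box and $D_1,\dots,D_k$ diagrams. Let $r_1,\dots,r_k\in\Z^h$ be such that the linear forms $\langle\cdot,r_i\rangle$ are distinct. Then
\[
\lim_{L\to\infty}\frac{\#\{x\in\Z^h\ |\ x+r_i\in LU,\ D_W(x+r_i)=D_i\ \forall i\}}{L^h}=\vol(U)\,\mathfrak{S}(r).
\]
\end{theorem}

\begin{proof}
The case $k=1$ is Proposition \ref{prop:density}, so let $k\geq2$. Fix $L_n\to\infty$. For every box and every $r'\in(\Z^h)^k$, place a mass $L_n^{-h}$ at $x/L_n$ for each $x$ in the corresponding set. The limit of these measures has a density with values in $[0,1]$. Subtract $\mathfrak{S}(r')$ from it. As in Proposition \ref{prop:bundle}, we obtain functions $e_{r'}\colon\Qt\to[-1,1]$ which are locally independent of $y$ and satisfy
\begin{equation}
\label{eq:e}
e_{r'}(Mq)=e_{M^{-1}r'}(q)\qquad\text{for }M\in\Gamma.
\end{equation}
We must show that $e_r=0$ almost everywhere.

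Let $w$ be a continuous function with compact support on the unit area locus $\Qt_1$, such that $|w|\le1$ and the numbers $\langle x,r_i\rangle$ are distinct on its support. These numbers are distinct almost everywhere, and $e_r$ is invariant under rescaling $y$. It thus suffices to prove that $\int_{\Qt_1}we_r=0$.

Extend $w$ to the differentials of area in $[1/2,2]$, invariantly under rescaling $y$. Define a bounded function on the corresponding part of $\Q$ by
\[
\Phi(q):=\sum_{M\in\Gamma}(we_r)(Mq)=\sum_{M\in\Gamma}w(Mq)\,e_{M^{-1}r}(q).
\]
It is invariant under rescaling $y$. By mixing, for every absolutely continuous probability measure $\beta$ on this region,
\begin{equation}
\label{eq:mix}
\lim_{t\to\infty}\int\Phi\circ g_t\,d\beta=c\int_{\Qt_1}we_r,
\end{equation}
where $c>0$ does not depend on $\beta$. We will choose $\beta$ so that the left side is small.

Fix $y_0\in\mathcal{C}$ with $\langle x_0,y_0\rangle=1$ and a box $W_0$ around $q(x_0,y_0)$. Let $\eta>0$ be small and let $B$ be the ball of radius $\eta$ about $y_0$. Choose $J$ so that the bound in Proposition \ref{prop:twists} is at most $\eta$. Choose an integer $j_0\geq J/\eta$ and let $I:=\{j_0,\dots,j_0+J-1\}$. By \eqref{eq:twist}, the sets $j_0^{-1}T^jB$ with $j\in I$ lie within $O(\eta)$ of $x_0$. Let $\beta_0$ be the average of their normalized Lebesgue measures. Let $\beta$ be the product of $\beta_0$ with normalized Lebesgue measure on $B$, regarded as a measure on $W_0$.

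On the rays through a neighborhood of the support of $\beta_0$ we have $D_{W_0}=H$. Indeed, an integer point on such a ray has the form $X=\lambda(x_0+\delta z)$, with $\lambda>0$, $\delta>0$ small, and $z$ near $y_0$. Both diagrams are obtained by applying to $q(x_0,z)$ a matrix of $\mathrm{GL}_2^+(\R)$ with first row $(\lambda,\lambda\delta)$, and the resulting vertical foliation depends only on that row.

By \eqref{eq:equiv}, the function $e_{r'}\circ g_t$ on $W_0$ is the one produced by our construction at the scales $e^{-t}L_n$. Proposition \ref{prop:twists}, at the scales $e^{-t}L_n/j_0$, therefore gives
\begin{equation}
\label{eq:small}
\Big|\int e_{r'}(g_t(x,y))\,d\beta_0(x)\Big|\leq\eta
\end{equation}
for every $t\geq0$, every separated $r'$, and almost every $y\in B$.

Fix a compact neighborhood $\mathcal{K}$ of the support of $w$ on which the numbers $\langle x,r_i\rangle$ remain distinct. Given $t\geq0$ and $y\in B$, let $p:=g_t(x_0,y)$. The points $g_t(x,y)$ with $x$ in the support of $\beta_0$ are at distance $O(\eta)$ from $p$, uniformly in $t$. So, for small $\eta$, an element $M\in\Gamma$ can contribute to $\Phi$ at one of these points only if $Mp\in\mathcal{K}$. The number of such $M$ is bounded in terms of $\mathcal{K}$.

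For such an $M$, the first coordinate of $Mp$ is $e^{-t}Mx_0$. Hence the numbers $\langle Mx_0,r_i\rangle$ are distinct, which means that $M^{-1}r$ is separated. Moreover, $w(Mg_t(x,y))$ differs from $w(Mp)$ by at most $\sigma(\eta)$, where $\sigma(\eta)\to0$ as $\eta\to0$ by the uniform continuity of $w$. Using \eqref{eq:small} and integrating over $y$, we get
\[
\Big|\int\Phi\circ g_t\,d\beta\Big|=O_{\mathcal{K}}(\eta+\sigma(\eta))\qquad\text{for all }t\geq0.
\]
Since $\eta$ is arbitrary, \eqref{eq:mix} shows that $\int_{\Qt_1}we_r=0$.
\end{proof}

\subsection*{Train tracks.} It remains to pass from period coordinates to weights.

\begin{proof}[Proof of Theorem \ref{theo:HL}]
Let $\Q$ be the principal stratum on $S$, with unlabeled zeros. All zeros have odd order, so anti-invariant relative cohomology coincides with anti-invariant absolute cohomology. The form $\langle\cdot,\cdot\rangle$ is thus non-degenerate, and Theorem \ref{theo:translates} applies to any distinct $r_1,\dots,r_k$.

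We use the standard construction of flat surfaces from train tracks; see \cite[\S3.4]{PH92}. Transverse recurrence provides a positive tangential measure on $\tau$ satisfying strict triangle inequalities in the complementary trigons. Given positive weights $u$, take for each branch a rectangle with width given by $u$ and height given by the tangential measure. Glue the rectangles at the switches and fold the boundary of each trigon onto a tripod. This yields a differential $q(u)\in\Q$ whose vertical foliation is carried by $\tau$ with weights $u$.

Lift this family to $\Qt$. The coordinate $x$ of $q(u)$ is an invertible linear function of $u$. It is integral exactly when $u$ is, because both conditions say that the vertical foliation is an integral multi-curve. We use this map to identify the two copies of $\Z^h$.

If $W$ is a box around $q(u)$, and $x$ is integral with $x/L$ near $u$, then $D_W(x)$ is the diagram of $q(x)$. So $x\in\mathrm{Mod}(S)\cdot\gamma$ exactly when $D_W(x)$ is one of the finitely many diagrams of type $\gamma$. Cover all but an arbitrarily small volume of $U$ by finitely many small disjoint cubes to which this applies. Use Theorem \ref{theo:translates} on each cube and sum over diagrams.
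\end{proof}

\subsection*{Further remarks.} By Proposition \ref{prop:density}, the congruence factors in our theorems depend only on orbits of the monodromy group. We compute them in two cases.

Consider first the principal stratum of a closed surface. By work of Baraglia \cite{Bar18}, $\Gamma$ contains the monodromy group of a skew-symmetric vanishing lattice structure on the anti-invariant homology $\mathcal{L}$ of $\widehat S$. By work of Janssen \cite{Jan83}, such a group contains every symplectic automorphism which is trivial on $\mathcal{L}^*/2\mathcal{L}$. The discriminant of $\mathcal{L}$ is a power of two, so $\Gamma$ contains a principal congruence subgroup whose level is a power of two. By strong approximation, the closure of $\Gamma$ is the product of an open $2$-adic group and $\prod_{p\text{ odd}}\mathrm{Sp}_h(\Z_p)$.

If $D$ is the diagram of a simple closed curve, then $x_D$ is primitive. So $\mathcal{O}_D$ is the product of an open subset of $\Z_2^h$ and the sets $\Z_p^h\setminus p\Z_p^h$ for odd $p$. This gives the singular series stated in \S1.

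Consider next the odd or the even non-hyperelliptic component of $\mathcal{H}(2g-2)$, with $g\geq4$. By work of Guti\'errez-Romo \cite{GR19}, $\Gamma$ is the subgroup of $\mathrm{Sp}_{2g}(\Z)$ preserving the spin quadratic form $\mathsf{q}$ modulo two. Let $\gamma$ be the type given by one cylinder of width one, and let $P(\gamma)$ be its frequency. Each of its diagrams has
\[
\mathcal{O}_D=\{z\in\Zh^{2g}\text{ primitive}\ |\ \mathsf{q}(z)=1\}.
\]

The proportion of vectors with $\mathsf{q}=1$ is $\alpha:=(1\pm2^{-g})/2$, with the plus sign in the odd case. Fix $z$ with $\mathsf{q}(z)=1$. Translation by $z$ reverses the value of $\mathsf{q}$ on the hyperplane $z^\perp$ modulo two. So the proportion of $z'$ with $\mathsf{q}(z')=\mathsf{q}(z+z')=1$ is $\alpha-1/4$. By Theorem \ref{theo:main}, the proportion of square-tiled surfaces whose vertical, horizontal, and diagonal core multi-curves are all simple closed curves converges to
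\[
P(\gamma)^3\cdot\frac{\alpha-1/4}{\alpha^2}\cdot\prod_{p\text{ odd}}\frac{1-2p^{-2g}}{(1-p^{-2g})^2}.
\]
This is positive and strictly smaller than $P(\gamma)^3$. In particular, the product formula for two directions does not extend to three without a congruence factor.

\end{document}
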